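\documentclass[10pt, a4paper]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[colorlinks]{hyperref}
\title{Subexponential Diameter and Short Laws\\ for Finite Groups of Lie Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}
\newtheorem{coroll}[thm]{Corollary}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\nul}{nul}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sol}{sol}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Out}{Out}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\maketitle

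\begin{abstract}
We prove that every connected Cayley graph of a finite simple group of Lie type of rank $r$ over $\F_q$ has diameter at most $\exp(O(r^{1-\gamma}(\log q)^{3/4}))$, where $\gamma>0$ is absolute. For a classical group this is smaller than any fixed power of the size of the natural module, whereas the previous bound $q^{O(r\log^2 r)}$ was larger than any such power. We deduce that the shortest law for a simple classical group of dimension $n$ has length $q^{n/2+o(n)}$, uniformly in $q$, and that the polynomial diameter conjecture for transitive permutation groups reduces to the alternating groups. Along the way we show, without the Classification, that every nonabelian finite simple group $G$ has diameter at most $\exp(O(\sqrt{\log|G|}))$.
\end{abstract}

\tableofcontents

\section{Introduction}

A \emph{law} for a group $G$ is a non-trivial word in the free group $F_2$ which takes the value $1$ on every pair of elements of $G$. For finite $G$, let $\alpha(G)$ be the length of a shortest law. The best constructions of laws use random walks, and so depend on bounds for $\diam(G)$, the largest diameter of a connected Cayley graph of $G$. In this paper we prove a diameter bound for groups of Lie type which is subexponential in the rank, and use it to find the growth exponent of $\alpha(G)$ when the rank is unbounded.

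\subsection{Statement of Results}

All implied constants below are absolute.

\begin{thm}\label{main}
There is a constant $\gamma>0$ such that every finite simple group $G$ of Lie type, of rank $r$ over $\F_q$, satisfies
\[
\diam(G)\le\exp\big(O(r^{1-\gamma}(\log q)^{3/4})\big).
\]
\end{thm}

Thus $\diam(\SL_n(2))\le 2^{O(n^{1-\gamma})}$, and a simple classical group with natural module $V$ has diameter $|V|^{o(1)}$ as $|V|\to\infty$. The first stage of the proof applies to all simple groups and does not use the Classification of Finite Simple Groups (CFSG).

\begin{thm}\label{sqrt}
Every nonabelian finite simple group $G$ satisfies
\[
\diam(G)\le\exp\big(O(\sqrt{\log|G|})\big).
\]
\end{thm}

Our application to laws is as follows. By a unitary group over $\F_q$ we mean one whose natural module is defined over $\F_{q^2}$.

\begin{thm}\label{laws}
Let $G$ be a finite simple classical group over $\F_q$ with natural module of dimension $n$. Then $G$ has a law of length at most
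\[
q^{n/2}\exp\big(O(n^{1-\gamma}(\log q)^{3/4})\big),
\]
and every law for $G$ has length $\Omega(q^{n/2-2})$.
\end{thm}

For each fixed Lie type $X\neq{}^2B_2$, Bradford and Thom \cite[Theorem 1.1]{BT} showed that $\alpha(X(q))$ is $q^a$ up to a power of $\log q$, for an explicit integer $a=a(X,p)$. For the classical types $a=n/2+O(1)$. Using their theorem in bounded rank and Theorem \ref{laws} otherwise, we obtain a statement with no restriction on the type.

\begin{coroll}
As $G=X(q)$ ranges over the finite simple groups of Lie type other than the Suzuki groups, $\alpha(G)=q^{(1+o(1))a}$ as $|G|\to\infty$.
\end{coroll}

A conjecture dating from the 1980s asserts that transitive permutation groups of degree $d$ have diameter $d^{O(1)}$. Eberhard, Maini, Sabatini and Tracey \cite{EMST} reduced it to two cases: the alternating groups, and the bound $|V|^{O(1)}$ for simple classical groups. Either of Theorems \ref{main} and \ref{sqrt} settles the second case.

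\begin{coroll}\label{trans}
A transitive group of degree $d$ with no alternating composition factor has diameter $d^{O(1)}$. All transitive groups of degree $d$ have diameter $d^{O(1)}$ if and only if $\diam(\Alt(d))=d^{O(1)}$.
\end{coroll}

\subsection{Background}

Babai's conjecture \cite{BS} predicts that $\diam(G)=(\log|G|)^{O(1)}$ for nonabelian finite simple $G$. It is a theorem in bounded rank \cite{BGT,PS}, and Bajpai, Dona and Helfgott \cite{BDH} have made the dependence on the rank explicit for untwisted classical groups of large characteristic. For the alternating groups there is the quasipolynomial bound of Helfgott and Seress \cite{HS}.

Much less was known in large rank over small fields. Biswas and Yang \cite{BY} obtained $q^{O(r(\log r+\log q)^3)}$. Halasi, Mar\'oti, Pyber and Qiao \cite{HMPQ} improved this to $q^{O(r\log^2r)}$, which is recorded in \cite{EMST} as the best general bound. Without CFSG, Breuillard and Tointon \cite{BrTo} proved that $\diam(G)\le|G|^{o(1)}$.

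As for laws, Kozma and Thom \cite{KT} used element orders to show that $\alpha(G)\le q^{O(r)}$ in general, and that $\alpha(\PSL_n(q))\le q^{n-1}\exp(O(\sqrt n\log n))$. This is roughly the square of the lower bound coming from Hadad \cite{Had}. The random walk method of \cite{KT,BT} could not close this gap in large rank, since the diameter bounds exceeded the length of the laws already known.

Our results fall well short of Babai's conjecture. The constant $\gamma$ is very small, and for the alternating groups Theorem \ref{sqrt} is weaker than \cite{HS}.

\subsection{Outline of the Proof}

We work with a \emph{worst} generating set $S$, namely one with the smallest Kazhdan constant. In Section \ref{extremal} we show that a large ball for $S$ acts approximately on a Euclidean space of small dimension. If some non-trivial short element acted almost trivially there, then commutators and conjugates of it would form a generating set worse than $S$. Hence the ball embeds as a separated set of matrices, and a packing argument gives Theorem \ref{sqrt}.

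This part draws on the analytic proofs of Gromov's polynomial growth theorem. Determinants of Gram matrices come from Kleiner \cite{Kle}, almost harmonic functions from Shalom and Tao \cite{ST} and Lee and Makarychev \cite{LM}, and the covariance operators of a cocycle from Ozawa \cite{Oz}. We bound the determinant by adapting the Aleksandrov--Bakelman--Pucci method, which examines the maximum points of perturbed harmonic functions. The contraction of commutators is the classical one behind the theorems of Jordan and Bieberbach.

In Section \ref{matrices} we study a very large subset of $\GL_n(q)$ which grows slowly. We show that a large part of it lies in an algebra whose simple quotients are much smaller than $M_n(\F_q)$. In Section \ref{complete} we apply this to a ball for $S$. By induction the ball then contains a large $p$-subgroup, which is too big to embed as a separated set of small matrices. This proves Theorem \ref{main}.

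Laws are constructed in Section \ref{lawsect}. Generating pairs are handled as in \cite{KT,BT}. For the other pairs, an induction through maximal subgroups would take too many steps in large rank, and we replace it by one with $O(\log\log|G|)$ steps.

\section{Preliminaries and Extremal Generating Sets}\label{extremal}

\subsection{Notation}

Logarithms are natural, and $f\asymp g$ means $f=O(g)$ and $g=O(f)$. Given a generating set $S$, we write $|g|$ for word length in $S\cup S^{-1}$ and $B(R)=\{g:|g|\le R\}$. We put $y^x=x^{-1}yx$ and $[g,g']=g^{-1}g'^{-1}gg'$. The soluble radical of $H$ is $\sol(H)$. For a nonabelian finite simple group $T$, let $\mu(T)$ be the least index of a proper subgroup. Norms of operators are operator norms, and $u\otimes u$ is the operator $x\mapsto\langle x,u\rangle u$.

\subsection{Simple Groups and Diameters}

The results in this subsection are not used for Theorem \ref{sqrt} or in Section \ref{matrices}. The following standard consequences of CFSG can be read off from \cite[Chapter 5]{KL}.

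\begin{thm}\label{facts}
Let $T$ be a nonabelian finite simple group.
\begin{itemize}
\item[(i)] If $T$ has Lie type and rank $r$ over $\F_q$, then $\log|T|\asymp r^2\log q$ and $\log\mu(T)\asymp r\log q$.
\item[(ii)] $\Out(T)$ has order $O(\log|T|)$ and is soluble of derived length at most $3$.
\item[(iii)] $|T|$ is even, and is divisible by $3$ or $5$. Some Sylow subgroup $P$ of $T$ satisfies $\log|T|=O(\log|P|\log\log|T|)$.
\end{itemize}
\end{thm}

If $T$ is a section of a simple group $G$, then $\mu(T)\le\mu(G)$. Indeed, let $H\le G$ be minimal with quotient $T$. In the action of $G$ of degree $\mu(G)$, the stabilizer in $H$ of a point moved by $H$ has proper image in $T$.

\begin{thm}[\cite{BS,HS}]\label{perm}
Every subgroup of $\Sym(d)$ has diameter at most $\exp(O(\sqrt{d\log d}))$. Moreover $\diam(\Alt(d))\le\exp(O(\log^4d\log\log d))$.
\end{thm}

For a finite group $H$, let $\theta(H)$ be the maximum of $1$ and the ratios $\log\diam(T)/\log\mu(T)$, over the nonabelian composition factors $T$ of $H$.

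\begin{thm}[\cite{EMST}, Theorems 1.1, 1.2, Lemma 3.3, Corollary 1.5]\label{emst}
Let $H$ be a non-trivial finite group.
\begin{itemize}
\item[(i)] If $H$ is a direct product of nonabelian simple groups of diameter at most $D$, then $\diam(H)=O\big(D(\log|H|)^{31+5\theta(H)}\big)$.
\item[(ii)] If $H$ is soluble of exponent $e$, then $\diam(H)\le e(4\log_2|H|)^8$.
\item[(iii)] For any generating set of $H$, the derived subgroup $H^{(i)}$ is generated by elements of length at most $4^i\log_2|H|$.
\item[(iv)] If $H\le\Sym(d)$ is transitive, then $\diam(H)=O(d^{32+7\theta(H)})$.
\end{itemize}
\end{thm}

\subsection{Extremal Generating Sets}

For the rest of this section $G$ is a nonabelian finite simple group. It acts by left translation on the Euclidean space $\mathcal H$ of real functions on $G$ with sum zero. For a generating set $S$ put
\[
\kappa(S)=\min_{v\in\mathcal H,\ \|v\|=1}\ \max_{s\in S}\|sv-v\|,
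\qquad \kappa=\min_S\kappa(S).
\]
Call $S$ \emph{extremal} if $\kappa(S)=\kappa$ and no proper subset of $S$ generates $G$. Such sets exist, since discarding generators does not increase $\kappa(S)$.

For a generating set $S$ of size $k$, let
\[
\nu=\tfrac12\delta_1+\tfrac1{4k}\sum_{s\in S}(\delta_s+\delta_{s^{-1}}).
\]
Averaging over $\nu$ is a positive semidefinite operator on $\mathcal H$. Its largest eigenvalue is $1-\lambda$, where
\begin{equation}\label{gap}
\lambda=\min_{\|v\|=1}\frac1{4k}\sum_{s\in S}\|sv-v\|^2,
\qquad\text{so}\qquad \frac{\kappa(S)^2}{4k}\le\lambda\le\frac{\kappa(S)^2}4 .
\end{equation}

\begin{lem}\label{kappa}
The Cayley graph of $S$ has diameter at least $1/\kappa(S)$, and $\diam(G)=O(\kappa^{-2}\log^2|G|)$.
\end{lem}

\begin{proof}
For a unit vector $v$, the mean of $\|gv-v\|^2$ over $G$ is $2$. This gives the first claim. For the second we may assume $k\le\log_2|G|$. We have $\nu^{*t}(g)\ge|G|^{-1}-(1-\lambda)^t>0$ once $t\ge\lambda^{-1}\log|G|$. Now apply (\ref{gap}).
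\end{proof}

\begin{propn}\label{separated}
There is an absolute constant $R_0$ with the following property. Let $S$ be extremal, let $R$ be an integer with $R_0\le R\le1/\kappa$, and suppose that $h=\log|B(R)|$ is at most $R^{1/10000}$. Then there is an orthogonal projection $P$ on $\mathcal H$, of rank $N\le36h/\log R$, such that:
\begin{itemize}
\item[(i)] $\|gP-Pg\|\le|g|R^{-1/50}$ for all $g\in G$;
\item[(ii)] $\|(g-1)P\|>1/10$ for all $1\ne g\in B(R^{1/500})$.
\end{itemize}
\end{propn}

\subsection{Proof of Proposition \ref{separated}}

We take $R_0$ large enough for all the estimates below. By Lemma \ref{kappa} we have $|B(R)|>R$, so $h>\log R$ is also large. Put $k=|S|$ and $m=\lceil2h\rceil$. The first lemma is Milnor's argument \cite{Mil}; compare \cite[Lemma 3.1]{EMST}.

\begin{lem}\label{milnor}
We have $k\le2h$. If $y\ne1$ and $|y|\le\sqrt R$, then the conjugates $y^x$ with $x\in B(m)$ generate $G$. In particular one of them does not commute with $y$.
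\end{lem}

\begin{proof}
If $g_j\notin\langle g_1,\dots,g_{j-1}\rangle$ for $1\le j\le m$, then the $2^m>e^h$ products $g_m^{e_m}\cdots g_1^{e_1}$ with $e_j\in\{0,1\}$ are distinct. Hence $\sum|g_j|>R$. Since $S$ is a minimal generating set, it follows that $k<m$.

Let $N_j=\langle y^x:x\in B(j)\rangle$. If $N_j=N_{j+1}$, then $N_j$ is normal and so equals $G$. Thus if $N_m\ne G$ we can choose $g_j\in N_j\setminus N_{j-1}$ of length at most $\sqrt R+2m$ for each $j\le m$. These have total length at most $R$, a contradiction.
\end{proof}

Let $v$ be a unit eigenvector for $1-\lambda$, and put $\sigma=\max_{s\in S}\|sv-v\|$. By (\ref{gap}),
\begin{equation}\label{sigma}
\kappa\le\sigma\le\sqrt k\,\kappa,\qquad \lambda/\sigma\le1/R .
\end{equation}
Define $b(g)=(gv-v)/\sigma$. Then $b(gx)=b(g)+gb(x)$ and $\|b(g)\|\le|g|$. Let $X_j$ be the product of the first $j$ terms of a sequence of independent samples from $\nu$, and put
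\[
u_i=b(X_{i+1})-b(X_i),\qquad C_j=\sum_{0\le i<j}\E[u_i\otimes u_i].
\]
These operators increase with $j$, and conditioning on the first step gives
\begin{equation}\label{rec}
C_{j+1}=C_1+\sum_g\nu(g)\,gC_jg^{-1}.
\end{equation}
Set $t=\lfloor R^{1/20}\rfloor$, $w=R^{-1/6}$ and $\eta=R^{-1/50}$.

\begin{lem}\label{det}
We have $\log\det(1+C_t/w)\le3h$.
\end{lem}

\begin{proof}
Let $z$ be a standard Gaussian vector in $\mathcal H$. With probability at least $1-2(2k+2)e^{h-h^2/2}\ge1/2$ we have $|\langle z,u\rangle|\le h\|u\|$ for all vectors $u$ of the forms $b(g)$, $gv$ and $gb(s)$, where $g\in B(R)$ and $s\in S^{\pm1}$. Assume that this happens.

Put $\beta=R^{-1/3}$, and let $g\in B(R)$ maximize
\[
F(g)=\langle z,b(g)\rangle-\tfrac\beta2\|b(g)\|^2-\beta|g| .
\]
As $F(g)\ge F(1)=0$, we have $\beta\|b(g)\|\le2h$ and $|g|\le h^2/(2\beta^2)\le R/2$. Let
\[
\zeta_g=g^{-1}(z-\beta b(g)),\qquad \ell(x)=\langle\zeta_g,b(x)\rangle .
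\]
For $x\in B(t)$, the inequality $F(gx)\le F(g)$ gives $\ell(x)\le\beta t^2/2+\beta t\le2\beta t^2$. The values of $\ell$ at adjacent points of $B(t)$ differ by at most $3h$.

Since $\E\, b(X_j)=((1-\lambda)^j-1)v/\sigma$ and $|\langle\zeta_g,v\rangle|\le3h$, (\ref{sigma}) gives $|\E\,\ell(X_j)|\le3ht/R\le\beta t^2$ for $j\le t$. With the upper bound on $\ell$, this yields $\E|\ell(X_j)|\le5\beta t^2$. Therefore
\[
\langle C_t\zeta_g,\zeta_g\rangle=\sum_{i<t}\E\big(\ell(X_{i+1})-\ell(X_i)\big)^2\le30h\beta t^3\le w .
\]

On the other hand, for a fixed $g$ the vector $\zeta_g$ is a translate of a standard Gaussian, so
\[
\mathbb P\big[\langle C_t\zeta_g,\zeta_g\rangle\le w\big]
\le e^{1/2}\,\E\, e^{-\langle C_t\zeta_g,\zeta_g\rangle/2w}
\le e^{1/2}\det(1+C_t/w)^{-1/2}.
\]
Summing over $g\in B(R)$ gives $1/2\le e^{h+1/2}\det(1+C_t/w)^{-1/2}$.
\end{proof}

\begin{lem}\label{proj}
There is an orthogonal projection $P$ of rank at most $36h/\log R$ such that, for all $g\in G$,
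\[
\|gP-Pg\|\le|g|\eta,\qquad\|(1-P)b(g)\|\le|g|^2\eta .
\]
\end{lem}

\begin{proof}
By Lemma \ref{det} there is $j<t$ such that $D=w+C_j$ and $D'=w+C_{j+1}$ satisfy $\det D'\le e^{3h/t}\det D$. A positive semidefinite operator $A$ satisfies $1+\tr A\le\det(1+A)$. Taking $A=D^{-1/2}(D'-D)D^{-1/2}$, we obtain $\tr(D^{-1}(D'-D))\le4h/t$.

Use coordinates in an orthonormal eigenbasis of $D$, with eigenvalues $d_i$. By (\ref{rec}), the orthogonality of each $g$, and the symmetry of $\nu$,
\[
\tr(D^{-1}(D'-D))=\sum_g\nu(g)\Big(\sum_i\frac{b(g)_i^2}{d_i}+\frac12\sum_{i,l}g_{il}^2\frac{(d_i-d_l)^2}{d_id_l}\Big).
\]
For $g\in S^{\pm1}$, the expression in brackets is therefore at most $16kh/t\le32h^2/t$.

By Lemma \ref{det}, the number of $d_i\ge\sqrt w$ is at most $36h/\log R\le h$. So some open subinterval of $[1/2,1]$ of length $1/(4h)$ contains no $d_i$. Let $P$ be the projection to the eigenspaces above this interval. If $d_i$ and $d_l$ lie on opposite sides of it, then $(d_i-d_l)^2/(d_id_l)\ge1/(32h^2)$. Hence for $s\in S^{\pm1}$,
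\[
\|sP-Ps\|^2\le2048h^4/t\le\eta^2,\qquad\|(1-P)b(s)\|^2\le32h^2/t\le\eta^2 .
\]
The general case follows by induction on $|g|$, using $b(gs)=b(g)+gb(s)$.
\end{proof}

It remains to prove that this $P$ satisfies (ii). Write $\rho(g)=\|(g-1)P\|$. From Lemma \ref{proj} and the identity $gg'-g'g=(g-1)(g'-1)-(g'-1)(g-1)$ we obtain, for $|g|,|g'|\le L$,
\begin{align}
\rho(g^x)&\le\rho(g)+2|x|\eta,\label{conj}\\
\rho([g,g'])&\le2\rho(g)\rho(g')+4L\eta,\label{comm}\\
\|b([g,g'])\|&\le(\rho(g)+\rho(g'))L+4L^2\eta.\label{transl}
\end{align}
We use these with $L=R^{1/400}$.

Suppose that $1\ne y_0\in B(R^{1/500})$ and $\rho(y_0)\le1/10$. Let $I=\lceil\log_2\log R\rceil$. For $i\le I$, use Lemma \ref{milnor} to choose $x_i\in B(m)$ with
\[
y_{i+1}=[y_i,y_i^{x_i}]\ne1 .
\]
We have $|y_i|+2m\le4^i(|y_0|+2m)$, so $|y_i|+4m\le L$ throughout and the lemma does apply. While $\rho(y_i)\le1/8$, (\ref{conj}) and (\ref{comm}) give $\rho(y_{i+1})\le2\rho(y_i)^2+5L\eta$. By induction,
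\[
\rho(y_i)\le\max\big(2^{-2-2^i},10L\eta\big),
\]
and so $\rho(y_I)\le10L\eta$.

By Lemma \ref{milnor}, $S'=\{y_{I+1}^x:x\in B(m)\}$ generates $G$. Each $s\in S'$ is a commutator of two conjugates of $y_I$, each having length at most $L$ and $\rho\le11L\eta$. By (\ref{transl}) and (\ref{sigma}),
\[
\|sv-v\|=\sigma\|b(s)\|\le26L^2\eta\sqrt k\,\kappa<\kappa .
\]
Thus $\kappa(S')<\kappa$. This contradiction proves Proposition \ref{separated}.\qed

\subsection{Growth and $p$-Subgroups}

\begin{coroll}\label{growth}
There is an absolute constant $c_0>0$ such that, for $S$ extremal, $\log|B(R)|\ge c_0\log^2R$ for all integers $1\le R\le1/\kappa$.
\end{coroll}

\begin{proof}
Let $R$ be the least counterexample. Since $|B(R)|>R$, we have $R>e^{1/c_0}$. So for small $c_0$, Proposition \ref{separated} applies, with $N\le36c_0\log R$.

Let $R'=\lfloor R^{1/500}/2\rfloor$. For distinct $g,g'\in B(R')$,
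\[
\|PgP-Pg'P\|\ge\|(g-g')P\|-2R'R^{-1/50}>1/20 .
\]
The operators $PgP$ lie in the unit ball of a normed space of dimension $N^2$, so comparing volumes gives $|B(R')|\le41^{N^2}$. By the minimality of $R$,
\[
10^{-6}c_0\log^2R\le\log|B(R')|\le4(36c_0\log R)^2 ,
\]
which is false for $c_0\le10^{-10}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sqrt} and Corollary \ref{trans}]
Corollary \ref{growth} gives $1/\kappa\le\exp(O(\sqrt{\log|G|}))$, and the theorem follows from Lemma \ref{kappa}. By Theorem \ref{facts} (i), the ratio $\log\diam(T)/\log\mu(T)$ is therefore bounded over all non-alternating $T$. Now apply Theorem \ref{emst} (iv).
\end{proof}

\begin{coroll}\label{pgroup}
In the setting of Proposition \ref{separated}, every $p$-subgroup $U$ of $G$ contained in $B(R^{1/500})$ has order at most $(126N)^N$.
\end{coroll}

\begin{proof}
The average of $gPg^{-1}$ over $g\in U$ is within $\varepsilon=R^{1/500-1/50}$ of $P$. Its spectral projection $P'$ for $[1/2,1]$ has rank $N$, commutes with $U$, and is within $2\varepsilon$ of $P$. So $U$ has a unitary representation of degree $N$ in which every $g\ne1$ is at distance at least $1/20$ from the identity.

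Complex representations of $p$-groups are monomial, so $U$ has an abelian subgroup of index at most $N!$. Diagonalize this subgroup, and divide the unit circle into $126$ equal arcs. Distinct elements cannot have all corresponding eigenvalues in the same arcs, so the subgroup has order at most $126^N$.
\end{proof}

\section{Large Sets of Matrices with Slow Growth}\label{matrices}

In this section $V=\F_q^n$, and $\nul(x)=\dim\ker x$. Subalgebras contain the identity, and a subset of a group is \emph{symmetric} if it contains $1$ and is closed under inversion.

\subsection{Enlarging Kernels}

The first lemma concerns arbitrary sets of matrices. Its proof begins with dependent random choice, in the form called sifting in \cite{KM}.

\begin{lem}\label{increment}
Let $10\le k\le n$ and $0\le f\le n$ be integers, and let $Y\subseteq M_n(\F_q)$ be non-empty. Suppose that a proportion at least $q^{-k^2}$ of the pairs $(g,g')\in Y\times Y$ satisfy $\nul(g-g')\ge f$. Then a proportion at least $q^{-24kn}$ satisfy $\nul(g-g')\ge\min(f+k,n)$.
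\end{lem}

\begin{proof}
For $F\subseteq Y$ let $e(F)$ be the mean of $q^{\nul(g-g')}$ over $F\times F$. Put $s_j=\sum_{g,g'\in Y}q^{j\nul(g-g')}$. This sequence is log-convex, so
\[
s_{k+1}/s_k\ge(s_k/s_0)^{1/k}\ge q^{f-k}.
\]
For $Z\in V^k$, partition $Y$ into the fibres of $g\mapsto gZ$. Summing over all $Z$ and all fibres $F$, we have $s_k=\sum|F|^2$ and $s_{k+1}=\sum|F|^2e(F)$. Fibres smaller than $q^{-2kn}|Y|$ contribute at most $q^{n-kn}|Y|^2\le s_{k+1}/2$ to the second sum. So there is $F$ with
\[
|F|\ge q^{-2kn}|Y|,\qquad e(F)\ge q^{f-k}/2 .
\]
For $u,u'\in V$, let $\pi(u,u')$ be the proportion of $g\in F$ with $gu=u'$. Then $e(F)=\sum\pi(u,u')^2$. Let $\Gamma$ be the set of pairs with $\pi(u,u')>q^{-3k}$.

\emph{Case 1: the pairs outside $\Gamma$ contribute at least half of $e(F)$.} Choose a linear map $\tau:V\to\F_q^{3k}$ uniformly at random. Partition $F$ according to the value of $\tau g$, and choose a part $F'$ with probability proportional to its size.

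Fix $u$ and $\tau$, and consider the probability that $gu=g'u$ for independent uniform $g,g'\in F'$. By convexity it is at least the corresponding probability for the coarser partition by the value of $\tau gu$, which is
\[
\sum_{u'}\frac{\pi(u,u')^2}{\mathbb P_{g\in F}[\tau gu=\tau u']}.
\]
The mean of the denominator over $\tau$ is at most $\pi(u,u')+q^{-3k}$. By Jensen's inequality,
\[
\E\,e(F')\ge\sum_{u,u'}\frac{\pi(u,u')^2}{\pi(u,u')+q^{-3k}}\ge q^{f+2k}/8 .
\]
There are at most $q^{3kn}$ parts, so those smaller than $q^{-(3k+1)n}|F|$ contribute at most $1$. Hence some $F'$ has $|F'|\ge q^{-6kn}|Y|$ and $e(F')\ge q^{f+k}+1$. A proportion at least $q^{-n}$ of the pairs in $F'$ then satisfy $\nul(g-g')\ge f+k$, which suffices.

\emph{Case 2: $\Gamma$ contributes at least half of $e(F)$.} Then $|\Gamma|\ge q^{f-k}/4$. For a proportion at least $q^{-3k}/2$ of the elements $g\in F$, the graph of $g$ contains at least $q^{-3k}|\Gamma|/2$ points of $\Gamma$.

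Let $f'=\max(f-5k,0)$. If $f'>0$ then $q^{f'}\le q^{-3k}|\Gamma|/4$. So for each such $g$, a sequence of $f'$ random points of $\Gamma$ is linearly independent and lies on the graph of $g$ with probability at least $(q^{-3k}/4)^{f'}$. It follows that a proportion at least $(q^{-3k}/4)^{n+1}\ge q^{-4kn}$ of the elements of $F$ agree on some subspace of dimension $f'$. Pigeonholing their values on at most $6k$ further vectors, we find $q^{-12kn}|Y|$ elements of $Y$ which agree on a subspace of dimension $\min(f+k,n)$.
\end{proof}

\subsection{Elements of Small Rank}

Next we find an invariant subspace when many elements are close to the identity in rank. Passing from almost invariant to invariant subobjects is the subject of \cite{BL,KP}. Minimizing a submodular function is a known way to do this, which we adapt to a measure that is only approximately invariant.

\begin{lem}\label{smallrank}
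Let $n$ be large, $\log q\le n$, and let $k$ be a positive integer. Let $Y\subseteq\GL_n(q)$ be symmetric, with $|Y^{n^7}|\le q^{kn}|Y|$. Suppose that at least $q^{-25kn}|Y|$ elements $g\in Y^2$ satisfy $\rk(g-1)\le n/20$. Then there is $Z\in V^{600k}$ such that the elements of $Y^2$ fixing $Z$ preserve a common subspace of dimension $\lfloor n/2\rfloor$.
\end{lem}

\begin{proof}
Give $g\in H=\langle Y\rangle$ the weight $\omega(g)=\exp(-|g|/n^3)$, with length taken in $Y$. Elements longer than $n^7$ have total weight at most $1$, so $\omega(H)\le2q^{kn}|Y|$. Let $H_Z$ be the stabilizer of $Z\in V^{600k}$. Counting the tuples fixed by each element,
\begin{align*}
\sum_Z\omega(H_Z)&\ge\tfrac12q^{-25kn}|Y|\,q^{570kn},\\
\sum_Z\omega\{g\in H_Z:\rk(g-1)>n/10\}&\le2q^{kn}|Y|\,q^{540kn}.
\end{align*}
So we may fix $Z$ such that $\E\rk(g-1)\le3n/20$, where $g\in H_Z$ is chosen with probability proportional to $\omega(g)$.

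Let $\Delta_g=\{(u,gu):u\in V\}$. For $\xi\in[1/3,2/3]$ and a subspace $L\le V\oplus V$, put
\[
\Phi_\xi(L)=\E\dim(L+\Delta_g)-\xi\dim L .
\]
The function $\xi\mapsto\min_L\Phi_\xi(L)$ is concave and piecewise affine, with integer slopes in $[-2n,0]$. It is therefore affine on some interval of length $1/(8n)$. Fix $\xi$ to be the midpoint, write $\Phi=\Phi_\xi$, and let $L$ minimize $\Phi$. Then $L$ is a minimizer throughout the interval, so
\begin{equation}\label{margin}
\Phi(L'')\ge\Phi(L)+1/(16n)\quad\text{whenever }\dim L''>\dim L .
\end{equation}

Let $a\in Y^2\cap H_Z$ and $L'=(a\oplus1)L$. Multiplication by $a$ changes weights by a factor of at most $\exp(2/n^3)$, so $\Phi(L')\le\Phi(L)+6/n^2$. The function $\Phi$ is submodular, whence
\[
\Phi(L+L')\le\Phi(L)+\Phi(L')-\Phi(L\cap L')\le\Phi(L)+6/n^2 .
\]
By (\ref{margin}), $L'=L$. Let $W_1$ be the projection of $L$ to the first summand, and let $W_0=\{u:(u,0)\in L\}\le W_1$. Then $(a-1)W_1\subseteq W_0$, so $a$ preserves every subspace between $W_0$ and $W_1$.

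Finally, with $i_g=\dim(L\cap\Delta_g)$,
\[
\Phi(L)-(1-\xi)n=\E\big[(1-\xi)(\dim L-i_g)+\xi(n-i_g)\big].
\]
The same expression for $\Delta_1$ in place of $L$ equals $\E\rk(g-1)\le3n/20$. Since $\dim W_0\le\dim L-i_g$ and $\dim W_1\ge i_g$, we conclude that $\dim W_0\le0.45n$ and $\dim W_1\ge0.55n$.
\end{proof}

\subsection{Descent to a Subalgebra}

Put $M(n)=\lceil\exp(n^{1/4})\rceil$.

\begin{propn}\label{descent}
Let $n$ be large, $\log q\le n$, and let $k$ be an integer with $n^{4/5}\le k\le n$. Let $A\subseteq\GL_n(q)$ be symmetric and closed under multiplication by $\F_q^\times$. Suppose that
\[
|A|\ge q^{700kn},\qquad|A^{M(n)}|\le q^{n^{3/2}}|A| .
\]
Then some subalgebra $\mathcal C\subseteq M_n(\F_q)$ of dimension at most $0.95n^2$ contains at least $q^{k^2/2}$ elements of $A^2$.
\end{propn}

\begin{proof}
Suppose not, and put $Y_i=A^{5^i}$. We show by induction that, for $0\le i\le n/k+1$, a proportion at least $q^{-k^2}$ of the pairs in $Y_i$ satisfy $\nul(g-g')\ge ik$. This is trivial for $i=0$ and absurd for $i>n/k$. Note that $5^in^7\le M(n)$ throughout this range.

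Assume the claim for some $i\le n/k$. By Lemma \ref{increment}, at least $q^{-24kn}|Y_i|$ elements $y\in Y_i^2$ satisfy
\begin{equation}\label{newkernel}
\nul(y-1)\ge\min((i+1)k,n).
\end{equation}
Suppose that each of them has an eigenspace of dimension at least $0.95n$ over $\overline{\F}_q$. The eigenvalue must lie in $\F_q$, so after multiplying by scalars we may apply Lemma \ref{smallrank} to $Y_i$. At least $q^{-600kn}|A|\ge q^{k^2}$ elements of $A^2$ fix the resulting tuple $Z$. They lie in the algebra preserving a subspace of dimension $\lfloor n/2\rfloor$, contrary to our assumption.

Hence some $y$ satisfying (\ref{newkernel}) has all eigenspaces of dimension less than $0.95n$. In particular $y\ne1$, so $\nul(y-1)\ge(i+1)k$. By the Jordan normal form, the centralizer of $y$ in $M_n(\F_q)$ has dimension at most $0.95n^2$. It thus contains fewer than $q^{k^2/2}$ elements of $A^2$, and there are at least $q^{-k^2/2}|A|$ conjugates $y^a$ with $a\in A$. The pairs $(g,gy^a)$ with $g,a\in A$ then make up a proportion at least $q^{-k^2/2-2n^{3/2}}\ge q^{-k^2}$ of the pairs in $Y_{i+1}$. This completes the induction.
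\end{proof}

\begin{propn}\label{iterated}
For each $\varepsilon>0$ there is $\delta>0$ such that the following holds whenever $n$ is large in terms of $\varepsilon$ and $\log q\le\sqrt n$. Let $A\subseteq\GL_n(q)$ be symmetric, with
\[
|A|\ge q^{n^{2-\delta}},\qquad|A^{3M(n)}|\le q^{n^{4/3}}|A| .
\]
Then there is a subalgebra $\mathcal B\subseteq M_n(\F_q)$ with $|A^2\cap\mathcal B|\ge q^{n^{1.9}}$, all of whose simple quotients have $\F_q$-dimension at most $\varepsilon n^2$.
\end{propn}

\begin{proof}
Write $M=M(n)$ and $K=q^{n^{4/3}}$. We first recall how slow growth passes to subgroups and quotients (see \cite{Hel}). Let $H$ be a subgroup and $X=A^2\cap H$. The set $A$ meets at least $|A|/|X|$ left cosets of $H$, so
\begin{equation}\label{sub}
|A^l\cap H|\le K|X|\quad\text{for }l<3M.
\end{equation}
For a homomorphism $\psi$ defined on $H$, we then have
\[
|\psi(X^M)|\,|X^2\cap\ker\psi|\le|X^{M+2}|\le K|X|\le K|\psi(X)|\,|X^2\cap\ker\psi|,
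\]
so that
\begin{equation}\label{quot}
|\psi(X)^M|\le K|\psi(X)| .
\end{equation}

Let $\delta=3^{-20/\varepsilon-1}/10$. Starting from $\mathcal B_0=M_n(\F_q)$, we construct subalgebras $\mathcal B_i$ such that, with $X_i=A^2\cap\mathcal B_i$,
\[
\dim\mathcal B_i\le(1-i\varepsilon/20)n^2,\qquad\log_q|X_i|\ge n^{2-3^i\delta}.
\]
The first inequality forces $i\le20/\varepsilon$. So it suffices to construct $\mathcal B_{i+1}$ whenever there is a surjection $\psi:\mathcal B_i\to M_m(\F_{q^e})$ with $m^2e>\varepsilon n^2$. The corresponding simple module is a composition factor of $V$, so $me\le n$. Hence $m>\varepsilon n$ and $e<1/\varepsilon$.

Put $k=\lfloor n^{1-3^i\delta}/1400\rfloor$. If $|\psi(X_i)|\le|X_i|^{1/2}$, let $\mathcal C$ be the centre of $M_m(\F_{q^e})$. Otherwise, by (\ref{quot}), Proposition \ref{descent} applies with this $k$ to $\F_{q^e}^\times\psi(X_i)\subseteq\GL_m(q^e)$, and we let $\mathcal C$ be the subalgebra it provides.

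In both cases $\mathcal B_{i+1}=\psi^{-1}(\mathcal C)$ has codimension at least $\varepsilon n^2/20$ in $\mathcal B_i$, and contains at least $q^{k^2/2-1}$ elements of $X_i^2$. By (\ref{sub}),
\[
\log_q|X_{i+1}|\ge k^2/2-1-n^{4/3}\ge n^{2-3^{i+1}\delta}.\qedhere
\]
\end{proof}

\section{Completing the Proof of Theorem \ref{main}}\label{complete}

We need one further lemma, which produces a $p$-subgroup consisting of short elements.

\begin{lem}\label{findp}
Let $n$ be large, and let $q$ be a power of $p$ with $\log q\le n^{1/10}$. Let $X\subseteq\GL_n(q)$ satisfy $|X|\ge\exp(n^{1.8})$. Suppose that all nonabelian composition factors of $H=\langle X\rangle$ have diameter at most $D$, where $D\ge1$. Then $H$ has a $p$-subgroup of order at least $\exp(n^{1.5})$, all of whose elements have length at most $D\exp(n^{0.6})$ in $X$.
\end{lem}

\begin{proof}
Let $\Sigma=T_1\times\dots\times T_m$ be the socle of $\overline H=H/\sol(H)$. By Theorem \ref{facts} (iii), some prime $\ell\ne p$ divides at least half of the numbers $|T_i|$. So some $\ell$-subgroup of $H$ needs at least $m/2$ generators. Such a subgroup is monomial over $\overline{\F}_q$, and its diagonal part and its image in $\Sym(n)$ are each generated by $n$ elements. Thus $m\le4n$. By Theorem \ref{facts} (ii), $|\overline H:\Sigma|\le\exp(n^{1.1})$.

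We claim that some soluble subgroup $H_0\le H$ contains at least $\exp(n^{1.6})$ elements of length at most $D\exp(n^{0.55})$. If $|\Sigma|\le\exp(n^{1.7})$, then the elements of $X^{-1}X\cap\sol(H)$ will do.

Otherwise, by Theorem \ref{facts} (iii), a product of Sylow subgroups of the $T_i$ has order at least $\exp(n^{1.6})$. Let $H_0$ be its preimage. It suffices to bound the lengths of the elements of $\Sigma$ in $\overline H$. By Schreier's lemma and Theorem \ref{perm}, the kernel of the action of $\overline H$ on $\{T_1,\dots,T_m\}$ is generated by elements of length at most $\exp(n^{0.51})$. The third derived subgroup of this kernel is $\Sigma$. So by Theorem \ref{emst} (iii), $\Sigma$ is generated by elements of length at most $\exp(n^{0.52})$. Theorems \ref{sqrt} and \ref{perm} give $\theta(\Sigma)=O(\log^4n)$, so $\diam(\Sigma)\le D\exp(O(\log^5n))$ by Theorem \ref{emst} (i). This proves the claim.

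The P\'alfy--Wolf theorem \cite{Pal,Wolf} states that a completely reducible soluble subgroup of $\GL_n(q)$ has order at most $q^{9n/4}$. Hence $|H_0:O_p(H_0)|\le q^{3n}$, and $O_p(H_0)$ contains at least $\exp(n^{1.5})$ elements of length at most $2D\exp(n^{0.55})$. They generate a $p$-group of exponent at most $pn$, and we conclude by Theorem \ref{emst} (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Define $\varepsilon$ by $(3\varepsilon)^{1/5}=10^{-5}$, take $\delta$ from Proposition \ref{iterated}, and put $\gamma=\min(\delta/2,1/100)$. For a nonabelian finite simple group $T$, let
\[
\phi(T)=(\log|T|)^{1/4-\gamma}(\log\mu(T))^{1/2+\gamma}.
\]
For groups of Lie type, $\phi(T)\asymp r^{1-\gamma}(\log q)^{3/4}$. We prove that
\begin{equation}\label{phi}
\diam(T)\le\exp(C\phi(T))
\end{equation}
for all $T$, where $C$ is a sufficiently large absolute constant.

Let $G$ be a counterexample of least order. By Theorem \ref{perm}, $G$ has Lie type, and Theorem \ref{sqrt} gives $C(\log q)^{1/4}=O(r^\gamma)$. So $G$ is classical, of rank as large as we please. From now on let $\F_q^n$ denote the natural module, replacing $q$ by $q^2$ in the unitary case. Then
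\[
G\le\PGL_n(q),\qquad|G|\ge q^{n^2/3},\qquad\log q\le n^{4\gamma}.
\]

Let $S$ be extremal, and put $R=\lfloor\exp(C\phi(G)/3)\rfloor$. Then $R\le1/\kappa$ by Lemma \ref{kappa}, and $\log R\asymp Cn^{1-\gamma}(\log q)^{3/4}$. Proposition \ref{separated} applies, with
\[
N\le36n^2\log q/\log R\le n^{1+2\gamma}.
\]

Consider the radii $L_j=\lceil R^{1/2000}\rceil(3M(n))^j$ for $0\le j\le\lceil n^{2/3}\rceil$. All of them are at most $R^{1/1000}$. Since $|G|\le q^{n^2}$, some consecutive pair satisfies $|B(L_{j+1})|\le q^{n^{4/3}}|B(L_j)|$. Let $A$ be the preimage of $B(L_j)$ in $\GL_n(q)$. By Corollary \ref{growth},
\[
\log|A|\ge c_0(\log R/2000)^2\ge n^{2-\delta}\log q .
\]
Let $\mathcal B$ be given by Proposition \ref{iterated}, and put $X=A^2\cap\mathcal B$.

Every nonabelian composition factor $T$ of $\langle X\rangle$ is a section of the unit group of a simple quotient of $\mathcal B$. Thus $|T|\le q^{\varepsilon n^2}\le|G|^{3\varepsilon}$. As $T$ is also a section of $G$, we have $\mu(T)\le\mu(G)$, and so $\phi(T)\le10^{-5}\phi(G)$. By the minimality of $G$, $\diam(T)\le R^{1/10000}$.

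Lemma \ref{findp} now gives a $p$-subgroup of $\langle X\rangle$ of order at least $\exp(n^{1.5})$. It embeds in $G$, and its elements have length in $S$ at most
\[
2R^{1/1000}R^{1/10000}\exp(n^{0.6})\le R^{1/500}.
\]
Corollary \ref{pgroup} bounds its order by $(126N)^N<\exp(n^{1.5})$, a contradiction.
\end{proof}

\section{Laws for Classical Groups}\label{lawsect}

Let $G$, $n$ and $q$ be as in Theorem \ref{laws}, let $p$ be the characteristic, and put $E=\exp(\phi(G))$. By (\ref{phi}), every nonabelian simple section of $G$ has diameter at most $E^{O(1)}$.

We use two standard operations on non-trivial words. Given $w_1,\dots,w_m$, there is a non-trivial word of length at most $16m^2\max|w_i|$ which vanishes on every pair on which some $w_i$ vanishes \cite[Lemma 2.2]{KT}. We call it their \emph{union}. Given $w$ and $w'$, choose a free generator $x$ not commuting with $w'$, and put $w\circ w'=w(w',w'^x)$. This word is non-trivial and has length at most $3|w||w'|$. It vanishes on $(g,h)$ whenever $w'(g,h)$ lies in a normal subgroup of $\langle g,h\rangle$ for which $w$ is a law.

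\subsection{Generating Pairs of Almost Simple Sections}

\begin{lem}\label{fields}
If $s$ is a power of $p$, and $\PSL_2(s)$ or ${}^2B_2(s)$ is a section of $G$, then $s\le\max(q^{n/2},64)$.
\end{lem}

\begin{proof}
Write $s=p^f$ and $q=p^e$, and assume that $s>64$ and $f>ne/2$. Zsigmondy's theorem gives a prime divisor of $|{}^2B_2(s)|$ modulo which $p$ has order $4f$. This prime does not divide $|\GL_n(q^2)|$, which excludes the Suzuki case.

Similarly, some prime $\ell$ dividing $|\PSL_2(s)|$ is such that $p$ has order $2f$ modulo $\ell$. It does not divide $|\GL_n(q)|$, so $G$ is unitary and $\ell$ divides $q^i-(-1)^i$ for some $i\le n$. This forces $i$ to be odd and $f=ie$, so that $i\ge3$ and $i>n/2$. Now take a prime modulo which $p$ has order $f$. It divides $|\PSL_2(s)|$, but it divides $q^j-(-1)^j$ only when $2i\mid j$. So it does not divide $|G|$, a contradiction.
\end{proof}

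\begin{lem}\label{orders}
There are at most $E^{O(1)}$ isomorphism types of nonabelian simple sections $T$ of $G$. For each there is a positive integer $e_T\le q^{n/2}E^{O(1)}$ such that a proportion at least $E^{-O(1)}$ of the elements of $T$ are non-trivial and have order dividing $e_T$.
\end{lem}

\begin{proof}
If $|T|\le E^{O(1)}$, take $e_T=|T|$. This covers the sporadic groups and any finite list of exceptions. It also covers the groups of Lie type in characteristic other than $p$. Indeed, by Feit and Tits \cite{FT}, $T$ embeds either in $\PGL_n(\overline{\F}_p)$ or in $\Sp_{2m}(2)$ with $2^m\le n$. Together with the degree bounds of Landazuri and Seitz \cite{LS}, this gives $|T|\le\exp(O(\log^2n))$.

Only $(\log|G|)^{O(1)}$ other groups can occur, which proves the first claim. For $T=\Alt(d)$, use the cycles of length $d$ or $d-1$. It remains to treat $T$ of Lie type and rank $l$ over $\F_s$, where $s$ is a power of $p$. Let $l_0$ be a large absolute constant.

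If $l<l_0$, then by \cite[Proposition 2.14]{BT} a proportion $\Omega(1)$ of the elements have order dividing an integer $e_T$, which is at most $s^2$ for types ${}^2D_l$ and ${}^3D_4$, and at most $s+1$ otherwise. These two types have sections $\PSL_2(s^2)$ and $\PSL_2(s^3)$ respectively. Every other type except ${}^2B_2$ has a section $\PSL_2(s)$. So $e_T=O(q^{n/2})$ by Lemma \ref{fields}.

If $l\ge l_0$, work in the simply connected cover of $T$. Its classes of maximal tori correspond to cycle types, or signed cycle types, in the Weyl group $W$. By \cite{NP}, the proportion of elements whose semisimple part lies in a torus of a given class is at least the density in $W$ of the corresponding (twisted) conjugacy class. Choose a class with $O(\sqrt l)$ cycles, each of length $1$ or $b=\lfloor\sqrt l\rfloor$. Its density is at least $l^{-O(\sqrt l)}\ge E^{-O(1)}$, and the torus has exponent dividing $s^{2b}-1$. Unipotent elements have order $O(pl)$, so we may take $e_T=O(ls^{3\sqrt l})$. Finally, $\mu(T)\le\mu(G)$ gives $l\log s=O(n\log q)$. Hence $s^{3\sqrt l}\le q^{n/2}$ if $l_0$ is large enough.
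\end{proof}

\begin{propn}\label{generating}
There is a non-trivial word $u$ of length at most $q^{n/2}E^{O(1)}$ which vanishes on every generating pair of every almost simple section of $G$.
\end{propn}

\begin{proof}
We follow \cite{KT,BT}. Let $L$ be such a section, with socle $T$. By Schreier's lemma, $\diam(L)\le4|\Out(T)|\diam(T)\le E^{O(1)}$. A lazy random word of length $O(\diam(L)^2\log|L|)$, evaluated at a generating pair, lies in a given subset of $L$ with at least half the uniform probability \cite[Theorem 2.11]{BT}. So a lazy random word of length $E^{O(1)}$ takes a non-trivial value of order dividing $e_T$ with probability at least $E^{-O(1)}$.

Up to isomorphism there are at most $E^{O(1)}|G|^{O(1)}$ pairs to consider. By the union bound, there are $E^{O(1)}$ non-trivial words $u_i$ of length at most $E^{O(1)}$ such that, on each pair, some $u_i^{e_T}$ vanishes. Let $u$ be the union of all the words $u_i^{e_T}$.
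\end{proof}

\subsection{Proof of Theorem \ref{laws}}

Put $\Lambda=\log\log|G|$. By \cite{KT}, $\Sym(d)$ has a law of length at most $\exp(O(\log^5d))$. Let $\tau$ be such a law for $d=\lceil\log|G|\rceil$. Let $\delta_i$ be a law of length $\exp(O(i))$ for all groups of derived length at most $i$, obtained by composing commutators. Soluble sections of $G$ have derived length at most some $l=O(\Lambda)$, by Glasby \cite{Gla}.

We construct words $w_j$ which are laws for all sections of $G$ of order at most $2^{2^j}$. Let $w_0=x^2$. Given $w_j$, let $w_j'$ be the union of $w_j\circ(\delta_3\circ\tau)$ and the word $u$ of Proposition \ref{generating}, and put $w_{j+1}=\delta_l\circ w_j'$.

To see that this works, let $H=\langle g,h\rangle$ be a section of order at most $2^{2^{j+1}}$. The group $H/\sol(H)$ is a subdirect product of the groups $L$ which it induces on its minimal normal subgroups $T^m$. If $m=1$, then $u$ vanishes on the image of $(g,h)$ in $L$. If $m\ge2$, then $|T|\le2^{2^j}$ and $L/T^m\le\Out(T)\wr\Sym(m)$, so $w_j\circ(\delta_3\circ\tau)$ is a law for $L$. Thus $w_j'(g,h)\in\sol(H)$, and $w_{j+1}(g,h)=1$.

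We have $|w_{j+1}|\le\exp(O(\Lambda^5))\max(|u|,|w_j|)$. After $O(\Lambda)$ steps we reach a law for $G$, of length at most
\[
\exp(O(\Lambda^6))\,|u|\le q^{n/2}E^{O(1)}.
\]
This is the required upper bound.

For the lower bound we may assume $n>4$. The group $\SL_2(q^b)$ embeds in $\Sp_{2b}(q)$, and hence in $\SL_{2b}(q)$ and $\SU_{2b}(q)$. An orthogonal group of dimension $n$ contains $\Omega^-_{4j}(q)$ whenever $4j<n$, and this contains $\Omega^-_4(q^j)\cong\PSL_2(q^{2j})$. So in every case $G$ has a section $\PSL_2(s)$ with $s\ge q^{n/2-2}$. By Hadad \cite{Had}, every law for $\PSL_2(s)$ has length at least $(s-1)/3$.\qed

\begin{thebibliography}{99}
\small

\bibitem{BS} L.~Babai and \'A.~Seress, On the diameter of permutation groups, \emph{European J. Combin.} 13 (1992).

\bibitem{BDH} J.~Bajpai, D.~Dona and H.~A.~Helfgott, Growth estimates and diameter bounds for untwisted classical groups, arXiv:2110.02942.

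\bibitem{BL} G.~M.~Bergman and H.~W.~Lenstra, Subgroups close to normal subgroups, \emph{J. Algebra} 127 (1989).

\bibitem{BY} A.~Biswas and Y.~Yang, A diameter bound for finite simple groups of large rank, \emph{J. London Math. Soc.} 95 (2017).

\bibitem{BT} H.~Bradford and A.~Thom, Short laws for finite groups of Lie type, arXiv preprint (2018).

\bibitem{BGT} E.~Breuillard, B.~Green and T.~Tao, Approximate subgroups of linear groups, \emph{Geom. Funct. Anal.} 21 (2011).

\bibitem{BrTo} E.~Breuillard and M.~Tointon, Nilprogressions and groups with moderate growth, \emph{Adv. Math.} 289 (2016).

\bibitem{EMST} S.~Eberhard, E.~Maini, L.~Sabatini and G.~Tracey, Diameter bounds for arbitrary finite groups and applications, arXiv:2604.15303.

\bibitem{FT} W.~Feit and J.~Tits, Projective representations of minimum degree of group extensions, \emph{Canad. J. Math.} 30 (1978).

\bibitem{Gla} S.~P.~Glasby, The composition and derived lengths of a soluble group, \emph{J. Algebra} 120 (1989).

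\bibitem{Had} U.~Hadad, On the shortest identity in finite simple groups of Lie type, \emph{J. Group Theory} 14 (2011).

\bibitem{HMPQ} Z.~Halasi, A.~Mar\'oti, L.~Pyber and Y.~Qiao, An improved diameter bound for finite simple groups of Lie type, \emph{Bull. London Math. Soc.} 51 (2019).

\bibitem{Hel} H.~A.~Helfgott, Growth in groups: ideas and perspectives, \emph{Bull. Amer. Math. Soc.} 52 (2015).

\bibitem{HS} H.~A.~Helfgott and \'A.~Seress, On the diameter of permutation groups, \emph{Ann. of Math.} 179 (2014).

\bibitem{KP} D.~Kazhdan and A.~Polishchuk, Almost invariant subspaces and operators, arXiv preprint (2021).

\bibitem{KM} Z.~Kelley and R.~Meka, Strong bounds for 3-progressions, \emph{Proc. FOCS} (2023).

\bibitem{KL} P.~Kleidman and M.~Liebeck, \emph{The Subgroup Structure of the Finite Classical Groups}, Cambridge University Press (1990).

\bibitem{Kle} B.~Kleiner, A new proof of Gromov's theorem on groups of polynomial growth, \emph{J. Amer. Math. Soc.} 23 (2010).

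\bibitem{KT} G.~Kozma and A.~Thom, Divisibility and laws in finite simple groups, \emph{Math. Ann.} 364 (2016).

\bibitem{LS} V.~Landazuri and G.~M.~Seitz, On the minimal degrees of projective representations of the finite Chevalley groups, \emph{J. Algebra} 32 (1974).

\bibitem{LM} J.~R.~Lee and Y.~Makarychev, Eigenvalue multiplicity and volume growth, arXiv:0806.1745.

\bibitem{Mil} J.~Milnor, Growth of finitely generated solvable groups, \emph{J. Differential Geom.} 2 (1968).

\bibitem{NP} A.~C.~Niemeyer and C.~E.~Praeger, Estimating proportions of elements in finite groups of Lie type, \emph{J. Algebra} 324 (2010).

\bibitem{Oz} N.~Ozawa, A functional analysis proof of Gromov's polynomial growth theorem, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 51 (2018).

\bibitem{Pal} P.~P.~P\'alfy, A polynomial bound for the orders of primitive solvable groups, \emph{J. Algebra} 77 (1982).

\bibitem{PS} L.~Pyber and E.~Szab\'o, Growth in finite simple groups of Lie type, \emph{J. Amer. Math. Soc.} 29 (2016).

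\bibitem{ST} Y.~Shalom and T.~Tao, A finitary version of Gromov's polynomial growth theorem, \emph{Geom. Funct. Anal.} 20 (2010).

\bibitem{Wolf} T.~R.~Wolf, Solvable and nilpotent subgroups of $\GL(n,q^m)$, \emph{Canad. J. Math.} 34 (1982).

\end{thebibliography}

\end{document}
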